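\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\Fr}{\operatorname{Fr}}

\begin{document}
\title[Non-vanishing of $p$-adic heights]{Non-vanishing of $p$-adic heights in ring class families}
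\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a generic form of Schneider's non-degeneracy conjecture for every elliptic curve over $\Q$ without complex multiplication and every good ordinary prime $p$: the cyclotomic $p$-adic heights of Heegner points are generically non-zero in tame ring class families, and on infinitely many branches over the anticyclotomic $\Z_p$-extension.
We also show that an ordinary abelian variety with geometric endomorphism ring $\Z$ over a number field has infinitely many ring class twists with Selmer rank at most one and non-degenerate height pairing.
\end{abstract}

\maketitle

\section{Introduction}

We fix a prime $p$. Characters of finite order take values in $\bar\Q_p^\times$, and $G_K$ denotes the absolute Galois group of a field $K$.

\subsection{Schneider's conjecture}
Let $A$ be a polarized abelian variety over a number field $K$, with good ordinary reduction above $p$.
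For a character $\theta$ of $G_K$ of finite order, we write
$$
\Sel(\theta):=H^1_f(K,V_pA\otimes\theta)
$$
for the Bloch--Kato Selmer group with coefficients in $\bar\Q_p$.
It contains the twisted Mordell--Weil group $(A(K^{ab})\otimes\theta)^{G_K}$.
The cyclotomic $p$-adic height of Schneider \cite{Sch} and Mazur--Tate \cite{MT83} extends to a pairing
$$
h_p:\Sel(\theta)\times\Sel(\theta^{-1})\longrightarrow\bar\Q_p .
$$
Schneider's conjecture predicts that this pairing is non-degenerate.
In Iwasawa theory this amounts to a semi-simplicity statement, the counterpart over number fields of the semi-simplicity of Frobenius at the eigenvalue $1$.

The known theorems concern varieties with complex multiplication.
Bertrand \cite{Ber} showed by transcendence methods that rational points of infinite order on CM elliptic curves have non-zero height.
For such curves, generic non-vanishing along the anticyclotomic $\Z_p$-extension is due to Rubin \cite[Appendix]{AH}.
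Burungale--Disegni \cite{BuD} proved generic non-vanishing theorems for CM abelian varieties.
Without complex multiplication, one can verify examples numerically and propagate them in $p$-adic families of curves \cite{Wut}.
Generic non-vanishing along the anticyclotomic $\Z_p$-extension is conjectured, see \cite{MR02}.
We know of no earlier non-vanishing theorem for the heights of Heegner points that applies to all non-CM curves and all good ordinary primes.

\subsection{Heegner points}\label{subsec:heegner}
Let $E/\Q$ be an elliptic curve of conductor $N$ without complex multiplication, with good ordinary reduction at $p$.
Let $K\neq\Q(\sqrt{-1}),\Q(\sqrt{-3})$ be an imaginary quadratic field in which all primes dividing $N$ split.
For $c$ prime to $N$, let $H_c$ be the ring class field of conductor $c$ and let $y_c\in E(H_c)$ be the Heegner point.
For a ring class character $\theta$ of conductor $c$ we put
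$$
P(\theta):=\sum_{\sigma\in\Gal(H_c/K)}\sigma y_c\otimes\theta(\sigma)\ \in\ \Sel(\theta).
$$
We will use the following two results.
\begin{enumerate}
\item[(a)] (Cornut, Vatsal \cite{Cor,CV}.) Let $\ell\nmid N$ be a prime that is unramified in $K$. For $i\gg0$ there is a ring class character $\theta$ of conductor $\ell^i$ with $P(\theta)\neq0$.
\item[(b)] (Kolyvagin, Bertolini--Darmon, Nekov\'a\v r \cite{Kol,BD90,Nek07}.) If $P(\theta)\neq0$, then $\Sel(\theta)$ has dimension one.
\end{enumerate}

\subsection{Main results}
Let $E$, $K$ and $p$ be as above.

\begin{theorem}\label{thm:main}
There are infinitely many ring class characters $\theta$ of $K$, of conductor prime to $pN$, such that
$$
h_p\big(P(\theta),P(\theta^{-1})\big)\neq0 .
$$
In particular, Schneider's conjecture holds for these twists of $E$.
\end{theorem}

There is no assumption on the rank of $E$, on the Galois module $E[p]$, or on the splitting of $p$ in $K$, and $p=2$ is allowed.

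The non-vanishing is generic in the following sense.
Let $\chi$ be a ring class character of conductor prime to $N$ with $\chi^2\neq1$ and $P(\chi)\neq0$.
Such characters exist by (a).
Let $K_\chi$ be the field cut out by $\chi$, fix a large finite set $S$ of places as in Section \ref{subsec:conv}, and put
\begin{equation}\label{eq:Kn}
K_n:=K_\chi\big(\mu_{p^n},(\OO_{K,S}^\times)^{1/p^n}\big).
\end{equation}
Let $\mathcal P_n$ be the set of primes $q$, not below $S$, that split completely in $K_n$.
For $q\in\mathcal P_n$, class field theory provides a cyclic extension $K(q,n)\subset H_q$ of $K$ of degree $p^n$, see Lemma \ref{lem:eta}.

\begin{theorem}\label{thm:generic}
For every $\varepsilon>0$ there is an integer $b$ with the following property.
For all sufficiently large $n$, and all $q$ in a subset of $\mathcal P_n$ of relative density at least $1-\varepsilon$, we have
$$
h_p\big(P(\chi\psi),P(\chi^{-1}\psi^{-1})\big)\neq0
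$$
for all non-trivial characters $\psi$ of $\Gal(K(q,n)/K)$ whose order lies outside a set of at most $b$ powers of $p$.
\end{theorem}

The exceptional set of orders may depend on $q$ and $n$, but its size does not.
We also obtain the expected behaviour along the anticyclotomic $\Z_p$-extension $K_\infty^-/K$, on infinitely many branches.

\begin{corollary}\label{cor:tower}
Let $\theta$ be as in Theorem \ref{thm:main}.
For all but finitely many characters $\xi$ of $\Gal(K_\infty^-/K)$ of finite order, $\Sel(\theta\xi)$ is spanned by a non-zero linear combination of Heegner points, and $h_p$ is non-degenerate on it.
\end{corollary}

These results fall short of Schneider's conjecture itself.
They do not decide it for a character given in advance, and they do not cover the branch $\theta=1$ considered in \cite{MR02}.

\subsection{Abelian varieties over number fields}
Heegner points serve only to guarantee that the rank is exactly one.
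The rest of the argument is Galois-theoretic and needs no modularity.
For a quadratic extension $K/F$, a ring class character is a character of $G_K$ of finite order whose idele class character is trivial on the ideles of $F$.

\begin{theorem}\label{thm:abelian}
Let $K/F$ be a quadratic extension of number fields, and assume that $p$ is odd or that $K$ is totally imaginary.
Let $A/F$ be an abelian variety with $\End(A_{\bar F})=\Z$ and with good ordinary reduction above $p$.
Then there are infinitely many ring class characters $\theta$ of $p$-power order such that $\dim\Sel(\theta)\leq1$ and $h_p$ is non-degenerate on $\Sel(\theta)$.
\end{theorem}

One cannot ask for rank zero in general, because parity can force all these twists to have positive Selmer rank \cite{MR07}.

\subsection{The method}
A Selmer class lies in the kernel of $h_p$ exactly when it deforms to first order in the cyclotomic direction.
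If the height vanished for too many tame twists of $\chi$, then Cramer's rule would deform such a class further, modulo a large power of $p$, in a tame anticyclotomic direction.
Global reciprocity expresses the obstruction to this second deformation as the value of an explicit function $\Theta$ at the Frobenius of the auxiliary prime.
We show that $\Theta$ is non-zero almost everywhere.

The description of heights by deformations is taken from Nekov\'a\v r \cite{Nek06}.
Expansions in tame directions go back to Mazur--Tate \cite{MT87} and, for Heegner points, to Darmon \cite{Dar}.
The control of Selmer groups through auxiliary primes follows Kolyvagin \cite{Kol} and Mazur--Rubin \cite{MR18}.
The function $\Theta$ is built from a trivialized cup product, as are R\'edei symbols and the governing fields of \cite{Smi}.

\subsection{Organization of the paper}
Section \ref{sec:prelim} contains the facts on Selmer complexes and class field theory that we need.
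In Section \ref{sec:galois} we determine the values of cocycles on a suitable subgroup of $G_K$.
The function $\Theta$ is studied in Section \ref{sec:obstruction}.
In Section \ref{sec:minors} we use it to show that certain minors of a Selmer complex are non-zero, and in Section \ref{sec:proofs} we deduce the main results.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}\label{subsec:conv}
Until Section \ref{subsec:elliptic}, the data $K/F$, $A$ and $p$ are as in Theorem \ref{thm:abelian}.
We fix $\tau\in G_F\setminus G_K$ and write $\sigma^\tau=\tau\sigma\tau^{-1}$.
The conjugate of a place $w$ of $K$ is denoted by $\bar w$.
A ring class character $\theta$ satisfies $\theta(\sigma^\tau)=\theta(\sigma)^{-1}$ and $\theta(\tau^2)=1$.

Let $T=T_pA$ and $V=T\otimes\Q_p$, and let $\rho$ be the action of $G_F$ on $T$.
A polarization gives an alternating $G_F$-equivariant pairing $[\,,]:T\times T\to\Z_p(1)$, which is non-degenerate on $V$.
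For $v\mid p$ we have the ordinary filtration
$$
0\to T_v^+\to T\to T_v^-\to0 .
$$
Here $T_v^+$ is isotropic of rank $\dim A$, inertia acts on it by the cyclotomic character, and $T_v^-$ is unramified.
We let $\gamma:G_F\to\Z_p$ be the $p$-adic logarithm of the cyclotomic character.

We fix a ring class character $\chi$ with values in the ring of integers $O$ of a finite extension $L/\Q_p$.
We also fix a finite $\tau$-stable set $S$ of places of $K$ with $\Pic(\OO_{K,S})=0$.
It is required to contain the places above $p\infty$, the places of bad reduction, the places ramified in $K/F$ or for $\chi$, and at least one finite place not above $p$.
The fields $K_n$ of \eqref{eq:Kn} are then Galois over $F$.

All cochains are continuous.
For a character $\theta:G_K\to R^\times$ with values in a $\Z_p$-algebra $R$, we write $T(\theta)$ for $T\otimes R$ with the action $\rho\otimes\theta$.

\subsection{Selmer complexes}
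Let $R$ be a complete Noetherian local $\Z_p$-algebra with finite residue field.
Let $W$ be a finite set of places outside $S$, and let $X=T(\theta)$ for a continuous character $\theta:G_{K,S\cup W}\to R^\times$.
We put
$$
C_W(X):=\Cone\Big(R\Gamma(G_{K,S\cup W},X)\to\bigoplus_{v\mid p}R\Gamma(K_v,X_v^-)\oplus\bigoplus_{v\in W}R\Gamma(K_v,X)\Big)[-1]
$$
and $C(X):=C_\emptyset(X)$.
The groups involved have $p$-cohomological dimension at most two.
Hence these are perfect complexes of $R$-modules whose formation commutes with change of the coefficient ring, see \cite[Chapters 4 and 6]{Nek06}.
If $\theta$ is unramified at $W$, then localization gives an exact triangle
\begin{equation}\label{eq:triangle}
C_W(X)\longrightarrow C(X)\longrightarrow\bigoplus_{v\in W}\big[X\xrightarrow{\Fr_v-1}X\big],
\end{equation}
where the last complex sits in degrees $0$ and $1$.

\begin{lemma}\label{lem:two-term}
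If $W\neq\emptyset$, then $C_W(X)$ is represented by a complex $\phi:R^m\to R^m$ in degrees $1$ and $2$.
\end{lemma}

\begin{proof}
It suffices to show, when $R$ is a finite field, that $H^0$ and $H^3$ vanish and that the Euler characteristic is zero.
The group $H^0$ vanishes because $W\neq\emptyset$.
By the Poitou--Tate sequence, $H^2(G_{K,S\cup W},X)$ surjects onto the sum of the local groups $H^2(K_v,X)$ once a finite place is omitted.
As $S$ contains a finite place not above $p$, this gives $H^3=0$.
By Tate's formulas, the global complex and the sum of the complexes above $p$ both have Euler characteristic $-[K:\Q]\dim A$.
The complexes at $W$ have Euler characteristic zero.
\end{proof}

\subsection{The height pairing}
Let $\theta$ be a ring class character that is unramified outside $S\cup W$.
At a finite place $v\nmid p$, the complex $R\Gamma(K_v,V\otimes\theta)$ is acyclic.
At $v\mid p$ we have $H^0(K_v,V_v^-\otimes\theta)=0$.
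Thus, after inverting $p$, our complex agrees with that of Nekov\'a\v r, and
$$
H^1(C_W(T(\theta)))\otimes\bar\Q_p=\Sel(\theta).
$$
Let $s$ be a variable with $s^2=0$.
The sequence
$$
0\to T(\theta)\xrightarrow{\ s\ }T\big(\theta(1+s\gamma)\big)\to T(\theta)\to0
$$
defines a Bockstein map $\beta:H^1(C_W(T(\theta)))\to H^2(C_W(T(\theta)))$.
Up to a non-zero scalar, $h_p$ is the composite of $\beta$ with the duality isomorphism
$$
H^2(C_W(T(\theta)))\otimes\bar\Q_p\simeq\Sel(\theta^{-1})^\vee,
$$
see \cite[Sections 11.1 and 11.3]{Nek06}.
Conjugation by $\tau$ identifies $\Sel(\theta)$ with $\Sel(\theta^{-1})$.
Therefore $h_p$ is non-degenerate if and only if $\beta\otimes\bar\Q_p$ is injective.

\begin{definition}
We call $\theta$ \emph{regular} if $\dim\Sel(\theta)\leq1$ and $h_p$ is non-degenerate on $\Sel(\theta)$.
\end{definition}

\begin{lemma}\label{lem:regular}
Let $W\neq\emptyset$ and let the square matrix $\phi$ represent $C_W(T(\theta(1+s\gamma)))$.
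Then $\theta$ is regular if and only if $\det\phi\neq0$ in $\bar\Q_p[s]/(s^2)$.
\end{lemma}

\begin{proof}
The kernel of $\phi$ modulo $s$ is $\Sel(\theta)$.
If it has dimension at least two, then $\det\phi=0$, and if it vanishes, then $\det\phi\neq0$.
Suppose that it has dimension one.
Then $\theta$ fails to be regular if and only if $\ker\phi$ contains a vector that is non-zero modulo $s$.
Such a vector is killed by $\det\phi$, which forces $\det\phi=0$.
Conversely, if $\det\phi=0$, then some column of the adjugate of $\phi$ is such a vector.
\end{proof}

\subsection{Tame ring class characters}
A place $w\notin S$ is called \emph{$n$-admissible} if $w\neq\bar w$ and $w$ splits completely in $K_n$.

\begin{lemma}\label{lem:eta}
Let $w$ be $n$-admissible.
There is a homomorphism $\eta:G_K\to\Z/p^n$ which is unramified outside $\{w,\bar w\}$, surjective on the inertia group at $w$, trivial on the decomposition groups at $S$, and trivial on the ideles of $F$.
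In particular, $\eta(\sigma^\tau)=-\eta(\sigma)$.
\end{lemma}

\begin{proof}
Divide the idele class group by the groups $K_v^\times$ for $v\in S$, by the principal units at $w$, and by the units at all other places.
Since $\Pic(\OO_{K,S})=0$, the quotient is $k(w)^\times/\OO_{K,S}^\times$, where $k(w)$ is the residue field.
As $w$ splits completely in $K_n$, this group admits a surjection $\eta_0$ onto $\Z/p^n$.
We put $\eta(a)=\eta_0(a/\bar a)$ for an idele $a$.
\end{proof}

For $F=\Q$ and $w\mid q$, the field cut out by $\eta$ is the field $K(q,n)$ of the introduction.
We write $\Delta=\Z/p^n$ and view characters of $\Delta$ as ring class characters via $\eta$.
For $\nu\leq n$ there is a ring homomorphism
\begin{equation}\label{eq:first-order}
O[\Delta]\longrightarrow(O/p^\nu)[t]/(t^2),\qquad[i]\longmapsto1+it .
\end{equation}

\begin{lemma}\label{lem:zeros}
Assume that $f\in O[\Delta]$ has non-zero image under \eqref{eq:first-order}.
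Then the characters $\psi$ of $\Delta$ with $\psi(f)=0$ have at most $\nu[L:\Q_p]$ distinct orders.
\end{lemma}

\begin{proof}
Lift $f$ to a polynomial in $t=[1]-1$, and let $\varpi$ be a uniformizer of $O$.
If $f$ vanishes at characters of $b$ distinct orders, then it is divisible by the minimal polynomials over $O$ of $b$ pairwise non-conjugate elements $\zeta-1$.
Each of these polynomials lies in $(\varpi,t)$, so $f\in(\varpi,t)^b$.
This ideal maps to zero under \eqref{eq:first-order} if $b>\nu[L:\Q_p]$.
\end{proof}

\section{Galois actions}\label{sec:galois}

From now on we assume that $\chi^2\neq1$.
We put $V_{\pm}=T(\chi^{\pm1})\otimes_OL$ and
$$
G^0:=\bigcap_nG_{K_n},\qquad H:=G^0\cap\ker\rho .
$$
Both groups are normal in $G_F$.
The characters $\chi$ and $\gamma$ and the cyclotomic character are trivial on $G^0$.
By Faltings' theorems \cite{Fal}, $V$ is absolutely irreducible under every open subgroup of $G_K$.
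Hence $V_+$ and $V_-$ are absolutely irreducible and, as $\chi^2\neq1$, not isomorphic.

\begin{lemma}\label{lem:elements}
The following hold.
\begin{enumerate}
\item There is $\sigma_0\in G_K$ with $\chi(\sigma_0)=1$ and $\gamma(\sigma_0)\neq0$ such that $\rho(\sigma_0)$ is a scalar different from $1$.
\item There is $g\in G^0$ such that $\rho(g)-1$ is invertible on $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Lie algebra $\mathfrak g$ of $\rho(G_K)$ acts absolutely irreducibly.
So it is reductive, and its centre consists of scalars.
Inertia above $p$ provides an element $Y\in\mathfrak g$ with eigenvalues $0$ and $1$, each of multiplicity $\dim A$.
Since $Y$ has non-zero trace, $\mathfrak g$ contains the scalars.
This gives (1), because the cyclotomic character takes the value $a^2$ on an element acting by the scalar $a$.

The invertible element $Y-\frac12$ has trace zero and thus lies in $[\mathfrak g,\mathfrak g]$.
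Since $G_K/G^0$ is solvable, the Lie algebra of $\rho(G^0)$ contains $[\mathfrak g,\mathfrak g]$.
Exponentiating a small non-zero multiple of $Y-\frac12$ gives (2).
\end{proof}

\begin{lemma}\label{lem:span}
Let $x_1,\dots,x_i$ be cocycles whose classes in $H^1(K,V_+)$ are linearly independent, and let $y_1,\dots,y_j$ be cocycles whose classes in $H^1(K,V_-)$ are linearly independent.
Then the vectors
$$
(x_1(h),\dots,x_i(h),y_1(h),\dots,y_j(h)),\qquad h\in H,
$$
span $V_+^i\oplus V_-^j$ over $L$.
\end{lemma}

\begin{proof}
The span is a $G_K$-submodule.
Suppose that it is proper.
By Schur's lemma, a non-trivial linear combination $x$ of the $x$'s, or of the $y$'s, then vanishes on $H$.
Put $H_1=\ker\rho\cap\ker\chi$ and let $g$ be as in Lemma \ref{lem:elements}(2).
For $h\in H_1$, the commutator $ghg^{-1}h^{-1}$ lies in $H$, so that
$$
0=x(ghg^{-1}h^{-1})=(\rho(g)-1)x(h).
$$
Thus $x$ is inflated from $G_K/H_1$.
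The element $\sigma_0$ is central in this group and acts by a scalar different from $1$.
Hence $x$ is a coboundary, which is a contradiction.
\end{proof}

\section{An obstruction to deforming Selmer classes}\label{sec:obstruction}

Put $r=\dim\Sel(\chi)$. We distinguish three cases:
\begin{enumerate}
\item[(I)] $r\geq2$;
\item[(II)] $r=1$ and $h_p$ vanishes on $\Sel(\chi)$;
\item[(III)] $\chi$ is regular.
\end{enumerate}
In case (I) we put $B=O$ and $s=0$.
In the other cases we put $B=O[s]/(s^2)$.
We consider the $B$-modules
$$
M:=T\big(\chi(1+s\gamma)\big),\qquad M':=T\big(\chi^{-1}(1-s\gamma)\big).
$$
In this section we treat the cases (I) and (II).

\subsection{The function $\Theta$}
The $B$-linear extension of $[\,,]$ is a $G_K$-equivariant pairing $M\times M'\to B(1)$.
We let
$$
\langle\,,\rangle:M\times M'\longrightarrow O(1)
$$
be this pairing in case (I), and its coefficient of $s$ in case (II).
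For a cocycle $x$ with values in a twist of $T\otimes B$, we put
$$
x^\tau(\sigma):=\rho(\tau)^{-1}x(\sigma^\tau).
$$
This is a cocycle for the conjugate twist, in which $\chi$ is inverted and $\gamma$ is unchanged.

We choose cocycles $x:G_{K,S}\to M$ and $y:G_{K,S}\to M'$ as follows.
In case (I), we take cocycles $x$ and $x'$ that come from $O$-linearly independent classes in $H^1(C(M))$, and put $y=(x')^\tau$.
In case (II), the Bockstein map is torsion.
So there is a class in $H^1(C(M))$ whose reduction modulo $s$ is not torsion.
We let $x$ be a cocycle that comes from this class and put $y=\iota x^\tau$, where $\iota$ is the involution $s\mapsto-s$.
The letter $x$ will also denote the chosen class in $H^1(C(M))$.

At $v\mid p$, the classes of $x$ and $y$ come from $M_v^+$ and $M_v'^+$, which are orthogonal.
At the other finite places of $S$, the local cohomology groups are finite.
After multiplication by a power of $p$, we may therefore assume that $x$ and $y$ are coboundaries at those places.
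Then $x\cup y$ is locally trivial at all places of $S$.
Since $\Pic(\OO_{K,S})=0$, its class in $H^2(G_{K,S},O(1))$ vanishes.
We fix a cochain $z$ with $dz=x\cup y$, that is,
\begin{equation}\label{eq:z}
z(\sigma\sigma')=z(\sigma)+\sigma z(\sigma')-\langle x(\sigma),\sigma y(\sigma')\rangle .
\end{equation}

\begin{definition}
For $g\in G^0$ such that $\rho(g)-1$ is invertible on $V$, we define elements of $L(1)$ by
$$
\Phi(g):=z(g)-\big\langle(\rho(g)-1)^{-1}x(g),\,y(g)\big\rangle,\qquad
\Theta(g):=\Phi(g)-\tau^{-1}\Phi(g^\tau).
$$
\end{definition}

\begin{proposition}\label{prop:theta}
For every such $g$, we have $\Theta(hg)\neq0$ for almost all $h\in H$ with respect to the Haar measure.
\end{proposition}

\begin{proof}
Put $J=(\rho(g)-1)^{-1}$.
The operator $1+J=\rho(g)J$ is invertible.
Since $\rho(g)$ preserves $[\,,]$, the adjoint of $J$ is $-(1+J)$.

For $h\in H$ and any $\sigma$ we have $x(h\sigma)=x(h)+x(\sigma)$, and likewise for $y$.
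Together with \eqref{eq:z}, this shows that for $h,h'\in H$,
$$
\Phi(hh'g)-\Phi(hg)-\Phi(h'g)+\Phi(g)=-\langle(1+J)x(h),y(h')\rangle-\langle Jx(h'),y(h)\rangle .
$$
We apply the same formula to the conjugates by $\tau$ and subtract.
With
$$
u(h):=(x(h),y(h),x^\tau(h),y^\tau(h)),
$$
we find
\begin{equation}\label{eq:second}
\Theta(hh'g)-\Theta(hg)-\Theta(h'g)+\Theta(g)=D(u(h),u(h')),
\end{equation}
where $D$ is the $L$-bilinear form
$$
D(u,u')=-\langle(1+J)u_1,u_2'\rangle-\langle Ju_1',u_2\rangle+\langle(1+J)u_3,u_4'\rangle+\langle Ju_3',u_4\rangle .
$$
We claim that $D$ is non-zero on the $L$-span of $u(H)$.

In case (I), the equality $\chi(\tau^2)=1$ gives $y^\tau(h)=x'(h)$ for $h\in H$.
By Lemma \ref{lem:span}, the span is all of $V_+\oplus V_-\oplus V_-\oplus V_+$, and the claim is clear.

In case (II), let $\mathcal S\subset(M\oplus M')\otimes L$ be the span of the vectors $(x(h),y(h))$.
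It is $G_K$-stable, and it surjects onto $V_+\oplus V_-$ by Lemma \ref{lem:span}.
The element $\sigma_0$ acts by a scalar multiple of $(1+s\gamma(\sigma_0),1-s\gamma(\sigma_0))$.
So $\mathcal S$ is stable under $(s,-s)$, and therefore $\mathcal S=(M\oplus M')\otimes L$.
For $h\in H$ we have
$$
x^\tau(h)=\iota y(h),\qquad y^\tau(h)=\iota\big((1+s\gamma(\tau^2))x(h)\big).
$$
Hence, for all $a,a'\in V$, the span of $u(H)$ contains $(sa,0,0,-sa)$ and $(0,a',a',0)$.
The value of $D$ on these two vectors is
$$
-[(1+J)a,a']-[Ja',a]=-2\,[(1+J)a,a'] ,
$$
which is non-zero for suitable $a$ and $a'$. This proves the claim.

Suppose now that the closed set $Z=\{h\in H\mid\Theta(hg)=0\}$ has positive measure.
Translation is continuous on $L^1(H)$.
So there is an open subgroup $H'\subset H$ such that, for all $h,h'\in H'$, we can find $h_0\in Z$ with $hh_0,h'h_0,hh'h_0\in Z$.
The form $D$ depends only on $\rho(g)$.
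Applying \eqref{eq:second} to $h_0g$ in place of $g$, we see that $D$ vanishes on $u(H')\times u(H')$.
But $u$ is a homomorphism and $H'$ has finite index, so $u(H')$ and $u(H)$ have the same span.
This contradicts the claim.
\end{proof}

\subsection{Reciprocity}\label{subsec:reciprocity}
Fix $g\in G^0$ with $\delta:=\det(\rho(g)-1)\neq0$.
We replace $x,y,z$ by $\delta x,\delta y,\delta^2z$, which multiplies $\Theta$ by $\delta^2$.
Then $x(g)$ and $y(g)$ lie in the image of $\rho(g)-1$ on $M$ and $M'$, and similarly for $g^\tau$.
In particular, $\Theta(g)\in O(1)$.

For $\nu\geq1$ we choose an open subgroup $U_\nu\subset G_K$ that is normal in $G_F$ and acts trivially on $M/p^\nu$ and $M'/p^\nu$.
We also require that $x$, $y$ and $z$ modulo $p^\nu$ factor through $G_K/U_\nu$.
Let $n\geq\nu$, and let $w$ be an $n$-admissible place that has a Frobenius element in $gU_\nu$.
Put $W=\{w,\bar w\}$ and let $\eta$ be as in Lemma \ref{lem:eta}.
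We consider
\begin{equation}\label{eq:A}
\cA:=(B/p^\nu)[t]/(t^2),\qquad\widetilde M:=T\big(\chi(1+s\gamma)(1+t\eta)\big),
\end{equation}
where $\widetilde M$ is a module over $\cA$.

\begin{lemma}\label{lem:reciprocity}
Let $\kappa\in O$.
Assume that some class in $H^1(C_W(\widetilde M))$ maps to the class of $\kappa x$ in $H^1(G_{K,S\cup W},M/p^\nu)$.
Then $\kappa\,\Theta(g)\in p^\nu O(1)$.
\end{lemma}

\begin{proof}
We compute modulo $p^\nu$.
The image of the given class in $H^1(G_{K,S\cup W},\widetilde M)$ is represented by a cocycle $\kappa x+tx_1$.
The cocycle condition reads $dx_1=-\kappa\,\eta\cup x$.
Therefore
$$
\omega:=\kappa\,\eta\cup z-x_1\cup y
$$
is a $2$-cocycle on $G_{K,S\cup W}$ with values in $O(1)/p^\nu$.
Its local invariants at the places of $S\cup W$ sum to zero.

The archimedean places contribute nothing, by our assumption on $p$.
At a finite place $v\in S$, the character $\eta$ is trivial.
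So $x_1$ is a local cocycle and $\omega=-x_1\cup y$.
If $v\nmid p$, then $y$ is a coboundary.
If $v\mid p$, then $\widetilde M$ splits locally as $M/p^\nu\oplus tM/p^\nu$, and the local condition shows that the class of $x_1$ comes from $M_v^+/p^\nu$.
The class of $y$ comes from the orthogonal module $M_v'^+$.
In both cases, $\inv_v\omega=0$.

On the decomposition group at $w$ we have $x=da$ with $a=(\rho(g)-1)^{-1}x(g)$, because both sides are unramified and agree on Frobenius.
Likewise, $y$ is a coboundary there.
The cochain $\Phi_w:=z-a\cup y$ is thus an unramified homomorphism, and its value on Frobenius is $\Phi(g)$.
We have
$$
\omega=\kappa\,\eta\cup\Phi_w-(x_1-\kappa\,\eta\cup a)\cup y .
$$
The last term is the product of a cocycle and a coboundary.
Hence $\inv_w\omega=\kappa\inv_w(\eta\cup\Phi_w)$.

The same computation applies at $\bar w$, with $g^\tau$ in place of $g$.
We transport the result to $w$ by means of $\tau$, which changes the sign of $\eta$.
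Summing all invariants gives
$$
\kappa\inv_w(\eta\cup\Theta_w)=0,
$$
where $\Theta_w$ is the unramified homomorphism that sends Frobenius to $\Theta(g)$.
Since $\eta$ is surjective on inertia at $w$, local duality shows that cup product with $\eta$ is injective on unramified homomorphisms.
The lemma follows.
\end{proof}

\section{Non-vanishing of minors}\label{sec:minors}

We now allow all three cases.
We call $g\in G^0$ \emph{suitable} if $\delta=\det(\rho(g)-1)\neq0$ and if, in the cases (I) and (II), also $\Theta(g)\neq0$.
Suitable elements exist by Lemma \ref{lem:elements} and Proposition \ref{prop:theta}.
We keep the notation of Section \ref{subsec:reciprocity}; in case (III), the condition on $x,y,z$ in the choice of $U_\nu$ is omitted.

Let $w$ be $n$-admissible.
Consider the character $\chi(1+s\gamma)[\eta]$ with values in the local ring $B[\Delta]$.
By Lemma \ref{lem:two-term}, the corresponding complex $C_W$ is represented by an $m\times m$ matrix $\phi$ over $B[\Delta]$.
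We define an ideal $\cI\subset B[\Delta]$.
In case (I), it is generated by the minors of $\phi$ of size $m-r+1$.
In the other cases, it is generated by $\det\phi$.
By base change and Lemma \ref{lem:regular}, for every character $\psi$ of $\Delta$,
\begin{equation}\label{eq:criterion}
\psi(\cI)\neq0\quad\Longrightarrow\quad
\begin{cases}
\dim\Sel(\chi\psi)<r&\text{in case (I),}\\
\chi\psi\text{ is regular}&\text{in the cases (II) and (III).}
\end{cases}
\end{equation}

\begin{proposition}\label{prop:minors}
Let $g$ be suitable and let $j\geq0$.
If $\nu$ is sufficiently large, then for all $n\geq\nu$ and all $n$-admissible places $w$ with a Frobenius element in $gU_\nu$, the ideal $p^j\cI$ has non-zero image in $\cA$.
\end{proposition}

\begin{proof}
We take $\nu>v_p(\delta)$.
Then $(\Fr_w-1)M=(\rho(g)-1)M\supset\delta M$, and similarly at $\bar w$.
For $X=M$ or $X=T(\chi)$, the triangle \eqref{eq:triangle} therefore shows that $H^1(C_W(X))$ is a submodule of $H^1(C(X))$ that contains $\delta H^1(C(X))$.
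It also shows that the torsion submodule of $H^2(C_W(T(\chi)))$ has order bounded independently of $\nu$, $n$ and $w$.

Let $\phi_0$ be the matrix over $O$ obtained from $\phi$ by setting $s=0$ and applying the augmentation.
It represents $C_W(T(\chi))$.
After a change of bases over $O$, we may assume that
$$
\phi_0=\operatorname{diag}(d_1,\dots,d_{m-r},0,\dots,0).
$$
By the above bound, $d=d_1\cdots d_{m-r}$ divides $p^k$ for some $k$ that is independent of $\nu$, $n$ and $w$.
If $r=0$, the proposition thus holds for $\nu>j+k$.

Let $r\geq1$ and suppose that $p^j\cI$ maps to zero in $\cA$.
For $i>m-r$, consider the submatrix of $\phi$ with rows $1,\dots,m-r$ and columns $1,\dots,m-r,i$.
Its signed maximal minors form a vector $u_i\in B[\Delta]^m$, supported on these columns.
By Laplace expansion, the entries of $\phi u_i$ lie in $\cI$.
Moreover, $u_i$ reduces to $\pm d$ times the $i$-th basis vector of $O^m$.
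Since $H^1(C_W(\widetilde M))=\ker(\phi\otimes\cA)$, we obtain:
\begin{enumerate}
\item[$(\ast)$] for every $e\in H^1(C_W(T(\chi)))$, the class $p^{j+k}e$ modulo $p^\nu$ lifts to a class $\tilde e\in H^1(C_W(\widetilde M))$.
\end{enumerate}
We show that $(\ast)$ bounds $\nu$.

\emph{Case (I).} We take $e=x$.
Lemma \ref{lem:reciprocity} gives $p^{j+k}\Theta(g)\in p^\nu O(1)$, which fails for large $\nu$.

\emph{Case (II).} Let $e$ be the reduction of $x$ modulo $s$.
After enlarging $k$, we may assume that $p^kH^1(C(T(\chi)))\subset Oe$.
The torsion of $H^2(C_W(T(\chi)))$ is killed by $p^k$, so that
$$
p^{2k}H^1(C_W(T(\chi)/p^\nu))\subset Oe .
$$
Let $e'\in H^1(C_W(M/p^\nu))$ be the reduction of $\tilde e$ modulo $t$.
The class $e'-p^{j+k}x$ vanishes modulo $s$.
It therefore comes from $H^1(C_W(T(\chi)/p^\nu))$ through multiplication by $s$.
Hence
$$
p^{2k}e'=(p^{j+3k}+as)\,x\qquad\text{for some }a\in O .
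$$
It follows that $(p^{j+3k}-as)p^{2k}\tilde e$ is a lift of $p^{2j+6k}x$.
Lemma \ref{lem:reciprocity} gives $p^{2j+6k}\Theta(g)\in p^\nu O(1)$, which again fails for large $\nu$.

\emph{Case (III).} We fix a non-torsion class $e\in\delta H^1(C(T(\chi)))$.
As $\chi$ is regular, $\beta(e)\in H^2(C(T(\chi)))$ is not torsion.
By $(\ast)$, the class $p^{j+k}e$ modulo $p^\nu$ lifts to $H^1(C(M/p^\nu))$.
So $p^{j+k}\beta(e)$ is divisible by $p^\nu$ in the finitely generated $O$-module $H^2(C(T(\chi)))$.
This fails for large $\nu$, and the proposition is proved.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:abelian}}

\begin{proof}[Proof of Theorem \ref{thm:abelian}]
Lemma \ref{lem:eta}, applied with the trivial character, provides a ring class character $\chi$ of order $p^2$.
Choose a suitable element $g$, and let $\nu$ be as in Proposition \ref{prop:minors} for $j=0$.
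Since $g\in G^0$, Chebotarev's theorem gives, for every $n\geq\nu$, infinitely many $n$-admissible places $w$ with a Frobenius element in $gU_\nu$.

Take an element of $\cI$ with non-zero image in $\cA$, and apply Lemma \ref{lem:zeros} to one of its coefficients with respect to $s$.
For $n$ large we find a character $\psi$ of $\Delta$ of order greater than two with $\psi(\cI)\neq0$.
Then $\chi\psi$ has $p$-power order, and its square is ramified at $w$.

In case (I), \eqref{eq:criterion} gives $\dim\Sel(\chi\psi)<\dim\Sel(\chi)$.
We replace $\chi$ by $\chi\psi$, enlarge $O$ and $S$, and repeat the argument.
After finitely many steps we are in case (II) or (III).
Then $\chi\psi$ is regular by \eqref{eq:criterion}.
As $w$ varies, we obtain infinitely many regular characters.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:generic}}\label{subsec:elliptic}
Let now $F=\Q$, and let $A=E$ and $K$ be as in Section \ref{subsec:heegner}.
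By Serre's open image theorem \cite{Ser}, the torsion subgroup of $E(K^{ab})$ is finite.
We denote its order by $t_E$.

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Let $c$ be the conductor of $\chi$.
By (b) of Section \ref{subsec:heegner}, we are in case (II) or (III).
Choose a homomorphism $\pi_0:E(H_c)\to\Z$ whose linear extension does not vanish on $P(\chi)$.

Fix a suitable element $g$ and let $\nu>v_p(\delta)$.
Let $n\geq\nu$, and let $q\in\mathcal P_n$ lie below a place $w$ that has a Frobenius element in $gU_\nu$.
If a non-zero multiple of a point $Q\in E(H_{cq})$ lies in $E(H_c)$, then $t_EQ\in E(H_c)$.
Hence $t_E\pi_0$ extends to a homomorphism $\pi:E(H_{cq})\to\Z$.
We put
$$
\lambda:=\sum_{\sigma\in\Gal(H_{cq}/K)}\chi(\sigma)\,\pi(\sigma y_{cq})\,[\eta(\sigma)]\ \in\ O[\Delta].
$$
For $\psi\neq1$ we have $\psi(\lambda)=\pi(P(\chi\psi))$.

The prime $q$ splits in $K$, and the norm relation for Heegner points \cite[Section 3.1]{PR} reads
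$$
\operatorname{Tr}_{H_{cq}/H_c}y_{cq}=(a_q-\Fr_w-\Fr_{\bar w})\,y_c .
$$
Since $w$ and $\bar w$ split in $K_\chi$, the augmentation of $\lambda$ is
$$
\lambda_0=t_E\,(a_q-2)\,\pi_0(P(\chi)).
$$
As $\det\rho(g)=1$, we have $a_q-2\equiv\operatorname{tr}\rho(g)-2=-\delta$ modulo $p^\nu$.
So the valuation of $\lambda_0$ depends only on $g$, and we fix $j$ such that $\lambda_0^2$ divides $p^j$.
The image of $\lambda$ in $\cA$ has the form $\lambda_0+\lambda_1t$.
It divides $\lambda_0^2$, hence $p^j$.

We now take $\nu$ as in Proposition \ref{prop:minors} for this $j$.
Then $\lambda\det\phi$ has non-zero image in $\cA$.
By Lemma \ref{lem:zeros}, both $\psi(\lambda)$ and $\psi(\det\phi)$ are non-zero, unless the order of $\psi$ lies in a set of at most $\nu[L:\Q_p]$ elements.
For the remaining $\psi\neq1$, the character $\chi\psi$ is regular and $P(\chi\psi)\neq0$.
The point $P(\chi^{-1}\psi^{-1})$ is then non-zero as well, since it arises from $P(\chi\psi)$ by an automorphism of the cyclotomic field of coefficients.
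The two points span the two Selmer groups, so their height pairing is non-zero.

It remains to estimate the density.
The group $\rho(G^0)$ is open in $\operatorname{SL}(T)$, so almost all of its elements have trace different from $2$.
By Proposition \ref{prop:theta} and Fubini's theorem, almost every element of $G^0$ is suitable.
We can therefore choose finitely many suitable elements $g_i$, with associated integers $\nu_i$, such that
$$
\Omega:=\bigcup_ig_iU_{\nu_i}
$$
meets $G^0$ in a set of measure at least $1-\varepsilon$.
Put $U=\bigcap_iU_{\nu_i}$ and $b=[L:\Q_p]\max_i\nu_i$.
By compactness, $G_{K_n}$ and $G^0$ have the same image in $G_K/U$ for large $n$.
For such $n$, Chebotarev's theorem shows that the primes of $\mathcal P_n$ with a Frobenius element in $\Omega$ have relative density at least $1-\varepsilon$.
This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
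Let $\ell\nmid2pN$ be a prime that is unramified in $K$.
By (a) of Section \ref{subsec:heegner}, there is a character $\chi$ of conductor $\ell^i$, with $i\geq2$, such that $P(\chi)\neq0$.
Its order is divisible by $\ell$, so $\chi^2\neq1$.
We apply Theorem \ref{thm:generic} with $\varepsilon=\frac12$ and a large $n>b$.
This gives, for infinitely many primes $q$, a character of conductor $\ell^iq$ with the required property.
\end{proof}

\subsection{Proof of Corollary \ref{cor:tower}}

\begin{proof}[Proof of Corollary \ref{cor:tower}]
Let $c$ be the conductor of $\theta$.
We choose $O$ and $S$ adapted to $\theta$, and any non-empty set $W$.
Put $\Lambda=O[[\Gal(K_\infty^-/K)]]$ and let $\Xi:G_K\to\Lambda^\times$ be the tautological character.
By Lemma \ref{lem:two-term}, the complex $C_W(T(\theta\,\Xi\,(1+s\gamma)))$ is represented by a square matrix over $\Lambda[s]/(s^2)$.
Since $\theta$ is regular, its determinant is non-zero at the trivial character.
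By the Weierstrass preparation theorem and Lemma \ref{lem:regular}, $\theta\xi$ is regular for all but finitely many $\xi$.

It remains to produce points.
Let $\alpha\in\Z_p^\times$ be the unit root of $X^2-a_pX+p$.
By the norm relations, the points
$$
z_i:=\alpha^{-i}y_{cp^i}-\alpha^{-i-1}y_{cp^{i-1}}\in E(H_{cp^i})\otimes\Z_p,\qquad i\geq1,
$$
are compatible under traces, see \cite{PR,BD96}.
The trace of $z_1$ to $H_c$ is obtained from $y_c$ by applying
$$
(1-\alpha^{-1}\Fr_{\mathfrak p})(1-\alpha^{-1}\Fr_{\bar{\mathfrak p}}),\qquad1-\alpha^{-2},\qquad\text{or}\qquad1-\alpha^{-1}\Fr_{\mathfrak p},
$$
according as $p$ is split, inert or ramified in $K$.
The Kummer classes of the $z_i$ thus define an element
$$
\mathbf z\in\mathbf H:=H^1(G_{K,S},T(\theta\,\Xi))[1/p],
$$
whose specialization at each $\xi$ of finite order is a linear combination of Heegner points in $\Sel(\theta\xi)$.
As $\alpha$ is not a root of unity, the specialization at $\xi=1$ is a non-zero multiple of $P(\theta)$.
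In particular, $\mathbf z\neq0$.

The module $\mathbf H$ is finitely generated over the principal ideal domain $\Lambda[1/p]$.
It is torsion-free, because no twist of $V$ by a character has invariants under $G_K$.
So $\mathbf z$ is divisible by only finitely many primes $f$ of $\Lambda[1/p]$.
For each $f$, the quotient $\mathbf H/f$ injects into the cohomology of the corresponding specialization.
Hence $\mathbf z$ has non-zero specialization at all but finitely many $\xi$, which proves the corollary.
\end{proof}

\end{document}
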